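\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{topsep=4pt,itemsep=3pt,parsep=0pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}{Conjecture}

\newcommand{\N}{\mathbb N}
\newcommand{\Cc}{\mathscr C}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Oh}{\mathcal O}
\newcommand{\mw}{\mathrm{mw}}
\newcommand{\fw}{\mathrm{fw}}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\rep}{\mathrm{rep}}
\newcommand{\maj}{\mathrm{maj}}
\newcommand{\tr}{\mathrm{tr}}
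\newcommand{\sd}{\mathbin{\triangle}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Bounded Merge-Width Is the Dense Analogue\\ of Bounded Expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dreier, M\"ahlmann, Pilipczuk, and Toru\'nczyk proved that the $n$-vertex graphs of a monadically dependent class have radius-$r$ merge-width $n^{o(1)}$. We determine the merge-width of each such graph up to a polynomial and a change of radius: it is governed by the largest density of a graph whose $1$-subdivision can be defined in it in first-order logic. It follows that four properties of a graph class coincide: bounded merge-width, bounded flip-width, linear neighborhood complexity of all transductions, and bounded expansion of all weakly sparse transductions. This confirms conjectures of Toru\'nczyk, of Dreier and Toru\'nczyk, and of Bonamy and Geniet. The proof gives an algorithm that computes, in time $n^3(\log n)^{\Oh(1)}$, one merge sequence for all radii. On every class of bounded merge-width, its width at each radius is bounded by a constant.
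\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

A graph class $\Cc$ \emph{transduces} another class if, for a fixed first-order formula $\varphi(x,y)$, every graph of the second class arises as follows: color a graph of $\Cc$ with a bounded number of colors, join the pairs satisfying $\varphi$, and pass to an induced subgraph. A class that does not transduce all graphs is \emph{monadically dependent}. Among classes closed under subgraphs, these are exactly the nowhere dense ones~\cite{AA}. Sparsity theory~\cite{NO} also has the stricter notion of \emph{bounded expansion}, under which the bounds $n^{o(1)}$ typical of nowhere dense classes become constants.

Two families of graph parameters, both indexed by a radius $r$, were introduced to carry this picture over to dense graphs: the \emph{flip-width} $\fw_r$ of Toru\'nczyk~\cite{Tor} and the \emph{merge-width} $\mw_r$ of Dreier and Toru\'nczyk~\cite{DT}. Bounded merge-width implies bounded flip-width~\cite{DT}. Bounded flip-width in turn implies that every transducible class that is \emph{weakly sparse} (excludes some $K_{t,t}$ as a subgraph) has bounded expansion~\cite{Tor}. Both implications have been conjectured to be equivalences.

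\begin{conjecture}[\cite{Tor,DT}]\label{conj}
If every weakly sparse class transducible from $\Cc$ has bounded expansion, then $\Cc$ has bounded merge-width.
\end{conjecture}

An intermediate conjecture is due to Bonamy and Geniet~\cite[Conjecture~1.7]{BG}. Call a class \emph{translinear} if all classes that it transduces have linear neighborhood complexity. Classes of bounded merge-width are translinear~\cite{DT,BG}, and the conjecture asserts the converse. For monadically stable classes, the converse follows from the work of Dreier, Gajarsk\'y, and Pilipczuk~\cite{DGP}.

The strongest general result so far is that of Dreier, M\"ahlmann, Pilipczuk, and Toru\'nczyk~\cite{DMPT}, which builds on their work with McCarty~\cite{DMMPT}. For a monadically dependent class and a fixed $r$, they compute in time $n^{3+o(1)}$ a merge sequence of radius-$r$ width $n^{o(1)}$. For translinear classes, and hence for classes of bounded merge-width, they reach width $\Oh(\log^{12r+4}n)$. Constant width on classes of bounded merge-width was known to be attainable in time $2^n n^{\Oh(1)}$~\cite{DDG}. Attaining it in polynomial time is posed as an open problem in~\cite{DDG,DMT}.

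We replace these bounds by one in which $n$ does not appear, and prove a matching lower bound. For $q\in\N$, consider all graphs $H$ whose $1$-subdivision can be obtained from $G$ by the recipe above, with $q$ colors and a formula of quantifier rank at most $q$. The \emph{subdivision density} $\delta_q(G)$ is the maximum of $1$ and the ratios $|E(H)|/|V(H)|$ of these graphs.

\begin{theorem}\label{thm:main}
There is an algorithm that, given an $n$-vertex graph $G$, computes in time $n^3(\log n)^{\Oh(1)}$ a merge sequence $\Sigma(G)$ of length at most $\log_2 n+3$, such that the following holds for every monadically dependent class $\Cc$.
\begin{enumerate}[label=(\alph*)]
\item For every $r\in\N$ there are $q,c\in\N$ such that for all $G\in\Cc$, the radius-$r$ width of $\Sigma(G)$ is at most $c\cdot\delta_q(G)^c$.
\item For every $q\in\N$ there are $r,c\in\N$ such that $\delta_q(G)\le c\cdot\min(\mw_r(G),\fw_r(G))^c$ for all $G\in\Cc$.
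\end{enumerate}
\end{theorem}

The algorithm is given neither $\Cc$ nor $r$. The next corollary says that it recovers the main theorem of~\cite{DMPT}, and that its output is within a polynomial of the optimum at a larger radius.

\begin{corollary}\label{cor:main}
Let $\Cc$ be monadically dependent and $r\in\N$. For $G\in\Cc$, the radius-$r$ width of $\Sigma(G)$ is $n^{o(1)}$. It is also at most $c\cdot\min(\mw_{r'}(G),\fw_{r'}(G))^c$, where $r'$ and $c$ depend only on $\Cc$ and $r$.
\end{corollary}

\paragraph{Discussion.}
Applying Theorem~\ref{thm:main} to classes on which each $\delta_q$ is bounded proves Conjecture~\ref{conj}.

\begin{theorem}\label{thm:list}
For a graph class $\Cc$, the following are equivalent:
\begin{enumerate}[label=(\arabic*)]
\item $\Cc$ has bounded merge-width;
\item $\Cc$ has bounded flip-width;
\item $\Cc$ is translinear;
\item every weakly sparse class transducible from $\Cc$ has bounded expansion;
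\item for every $q$, the parameter $\delta_q$ is bounded on $\Cc$;
\item there is a function $f$ such that for all $G\in\Cc$ and $r\in\N$, the sequence $\Sigma(G)$ has radius-$r$ width at most $f(r)$.
\end{enumerate}
\end{theorem}

The implication (4)$\Rightarrow$(2) was conjectured in~\cite{Tor}, and (3)$\Rightarrow$(1) is the conjecture of Bonamy and Geniet. The implication (1)$\Rightarrow$(6) solves the algorithmic problem mentioned above. It also confirms the conjecture of Drabik et al.~\cite{DDG} that classes of bounded merge-width have \emph{universally} bounded merge-width, meaning that a single sequence serves all radii. Finally, everything known about bounded merge-width now applies to bounded flip-width. For instance, by~\cite{BG}, classes of bounded flip-width are $\chi$-bounded and have linear neighborhood complexity.

\section{Overview}\label{sec:overview}

As in~\cite{DMPT}, we work with the partitions $\Tt_s(B)$ of the vertex set into \emph{$s$-types} over a set $B$. Let $\gamma_s$ be the largest ratio between $|\Tt_s(B)|$ and $|B|$. The proof establishes three polynomial bounds that form a cycle: the numbers $\gamma_s$ are bounded in terms of subdivision density, merge-width in terms of the numbers $\gamma_s$, and subdivision density in terms of merge-width.

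\subsection{Counting types}

Suppose two definable partitions have $N$ parts each. Their common refinement describes a subdivided graph on at most $2N$ vertices, so it has $\Oh(\delta_q N)$ parts. We combine this with the induction on VC dimension of~\cite{DMMPT}, which is based on Hamming graphs. That induction loses a factor $\log^2|A|$ per round when it counts neighborhoods in a set $A$. We choose $A$ to maximize the ratio $K$ between the number of neighborhoods in $A$ and $|A|$. Then subsets of $A$ of size at most $|A|/K$ can be ignored, and the loss drops to $\Oh(\log K)$. The resulting inequality has $K$ on one side and a power of $\log K$ on the other, so it bounds $K$.

\subsection{Building the chain}

From~\cite{DMPT} we take the plan of constructing a chain $V(G)=B_0\supseteq\dots\supseteq B_m=\emptyset$ by rules that add vertices. We also take their rule for crossed parts, their majority argument for making a flip symmetric, and their passage from neighborhoods to balls. Their construction loses logarithmic factors in two places.

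First, their sets are computed one level at a time, and the errors of $\log n$ levels add up. We run the rules on \emph{all levels simultaneously}. A vertex added at a high level is also added to all lower levels, where it may trigger further rules. A short counting argument shows that the sizes still decay geometrically. When the process stops, every level satisfies its conditions with respect to the final sets, so there are no errors to add up.

Second, they use a vertex ordering of low alternation, and logarithmic alternation is unavoidable already for cographs (see~\cite{DMPT}). We instead split blocks of vertices as long as some neighborhood cuts a block into two heavy pieces. Afterwards, each vertex is adjacent to almost all or almost none of each heavy block, much as for the good sets in stable regularity~\cite{MS}. A small hitting set makes this majority depend only on the $1$-type. No packing lemma or special ordering is needed.

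Giving the rules for $s$-types a budget proportional to $2^{-s}$ lets us handle all radii at once.

\subsection{The lower bound}

Suppose a formula defines a subdivided graph in $G$. We show that its edges that are long in a given flip can be covered by polynomially many vertices. If the subdivided graph has larger minimum degree, then its vertices form a hideout in the sense of~\cite{Tor}. The polynomial bound comes from counting types with the Sauer--Shelah Lemma. A closely related polynomial bound on the number of types is proved in~\cite{DMT}.

\section{Preliminaries}\label{sec:prelims}

\paragraph{Basic notation.}
Let $\N=\{1,2,\dots\}$ and $[k]=\{1,\dots,k\}$. We write $\log$ for the binary logarithm. Graphs are finite, simple, non-empty, and given by adjacency matrices. The graph under consideration is $G$, with vertex set $V$ and $n=|V|$. Open and closed neighborhoods are $N(v)$ and $N[v]$. For a graph or a set of vertex pairs $R$, we write $\dist_R$ for distance in $R$, and $\Ball^r_R[U]$ for the set of vertices within distance $r$ of a vertex or set $U$. The \emph{$1$-subdivision} of $H$ replaces each edge by a path of length two; the original vertices are its \emph{branch vertices}.

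Fix a linear order on $V$. The \emph{representative} of a part of a partition is its least vertex, and $\rep(\Pp)$ is the set of representatives of $\Pp$. If $\Pp$ refines $\Qq$, then $\rep(\Qq)\subseteq\rep(\Pp)$.

\paragraph{Merge-width.}
A partition $\Pp$ of $V$ is \emph{homogeneous modulo} $R\subseteq\binom V2$ if for all $X,Y\in\Pp$, possibly equal, the pairs outside $R$ that join $X$ to $Y$ are all edges or all non-edges. A \emph{merge sequence} of length $m$ is a sequence $(\Pp_1,R_1),\dots,(\Pp_m,R_m)$ such that $\Pp_1$ consists of singletons, $\Pp_m=\{V\}$, each $\Pp_i$ is homogeneous modulo $R_i$, and, for $i<m$, $\Pp_i$ refines $\Pp_{i+1}$ and $R_i\subseteq R_{i+1}$. Its \emph{radius-$r$ width} is the least $k\in\N$ such that $\Ball^r_{R_{i+1}}[v]$ meets at most $k$ parts of $\Pp_i$, for all $i<m$ and $v\in V$. The minimum over all merge sequences is $\mw_r(G)$.

\paragraph{Flips and flip-width.}
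A \emph{$\Pp$-flip} of $G$ is obtained by complementing the adjacency between some pairs of parts of $\Pp$, where a part may be paired with itself. It is also a $\Pp'$-flip for every refinement $\Pp'$ of $\Pp$. A \emph{$k$-flip} is a $\Pp$-flip with $|\Pp|\le k$. In the game of radius $r$ and width $k$, we put $G_0=G$ and a runner picks a starting vertex. In round $i$, a flipper announces a $k$-flip $G_i$ of $G$, and then the runner moves along a path of length at most $r$ in $G_{i-1}$. The flipper wins if the runner arrives at a vertex isolated in $G_i$. The least $k$ for which the flipper can force a win is $\fw_r(G)$. A class has \emph{bounded} merge-width, or flip-width, if $\mw_r$, or $\fw_r$, is bounded on it for every $r$.

\paragraph{Transductions.}
A \emph{$q$-coloring} $G^+$ expands $G$ by $q$ unary predicates, not necessarily disjoint. A \emph{$q$-formula} is a first-order formula over $q$-colored graphs of quantifier rank at most $q$. The graph $\varphi(G^+)$ on $V$ joins distinct $u,v$ if $\varphi(u,v)\vee\varphi(v,u)$ holds. Thus $\delta_q(G)$ refers to $1$-subdivisions that occur as induced subgraphs of $\varphi(G^+)$, for a $q$-formula $\varphi(x,y)$ and a $q$-coloring $G^+$. It is non-decreasing in $q$.

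Let $\mathscr S_q(\Cc)$ be the class of all these $1$-subdivisions for $G\in\Cc$. It is transducible from $\Cc$, because there are finitely many $q$-formulas $\varphi(x,y)$ up to equivalence, and extra colors can select one. Transducibility is transitive. A class has \emph{linear neighborhood complexity} if, in its graphs, the number of sets $N(v)\cap A$ is $\Oh(|A|)$ for all non-empty $A$.

\paragraph{VC dimension.}
A set system \emph{shatters} $W$ if every subset of $W$ is the intersection of $W$ with a member. Its \emph{VC dimension} is the largest size of a shattered set. Its \emph{Hamming graph} joins two members that differ in exactly one element. We use three standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{f:ss} A set system of VC dimension at most $d$ on $N$ elements has at most $(N+1)^d$ members~\cite{Sauer,Shelah}.
\item\label{f:hlw} The Hamming graph of a set system $\Ff$ of VC dimension at most $d$ has at most $d|\Ff|$ edges~\cite[Lemma~2.4]{HLW}.
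\item\label{f:bs} If $\Cc$ is monadically dependent and $\theta(\bar x;\bar y)$ is a formula over colored graphs, then the set systems $\{\{\bar b:\theta(\bar a;\bar b)\}:\bar a\}$ have bounded VC dimension over all colorings of graphs in $\Cc$~\cite{BS}.
\end{enumerate}

\paragraph{Types.}
We use the types of~\cite{DMPT}. The \emph{attachment} of $u$ to a set $Q$ is the subset of $\{0,1\}$ that contains $1$ if $u$ has a neighbor in $Q$, and contains $0$ if $u$ has a non-neighbor in $Q\setminus\{u\}$. We say that $u$ \emph{crosses} $Q$ if the attachment is $\{0,1\}$; here $u\in Q$ is allowed.

Let $B\subseteq V$. The partition $\Tt_1(B)$ into \emph{$1$-types over $B$} makes the vertices of $B$ singletons, and groups the other vertices by their neighborhoods in $B$. Two vertices lie in the same part of $\Tt_{s+1}(B)$, or have the same \emph{$(s+1)$-type}, if they have the same $s$-type and the same attachment to every part of $\Tt_s(B)$. For each $s$, equality of $s$-types is defined by a fixed formula with a color for $B$.

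The attachment to a union of sets is the union of the attachments. Hence, by induction, $\Tt_s(B')$ refines $\Tt_s(B)$ whenever $B\subseteq B'$. Let $\gamma_s=\gamma_s(G)$ be the least integer with
\[|\Tt_s(B)|\le\gamma_s\cdot\max(|B|,1)\qquad\text{for all }B\subseteq V.\]
Then $1\le\gamma_1\le\gamma_2\le\dots\le n$.

\section{Two key theorems, and derivation of the main result}\label{sec:derive}

Part (a) of Theorem~\ref{thm:main} rests on the next two statements, which are proved in Sections~\ref{sec:count} and~\ref{sec:chain}. Part (b) is proved in Section~\ref{sec:lower}.

\begin{theorem}[Counting Theorem]\label{thm:count}
For every monadically dependent class $\Cc$ and $s\in\N$ there are $q,c\in\N$ such that $\gamma_s(G)\le c\cdot\delta_q(G)^c$ for all $G\in\Cc$.
\end{theorem}

\begin{theorem}[Chain Theorem]\label{thm:chain}
Given any graph $G$, one can compute in time $n^3(\log n)^{\Oh(1)}$ sets $V=B_0\supseteq B_1\supseteq\dots\supseteq B_m=\emptyset$, where $m=\lfloor\log n\rfloor+1$, with the following property. For all $i\in[m]$ and $s\ge2$ there is a $\Tt_2(B_i)$-flip $H$ of $G$ in which every closed neighborhood meets at most $(2^{s+7}\gamma_s)^4$ parts of $\Tt_s(B_{i-1})$.
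\end{theorem}

Two lemmas turn such a chain into a merge sequence. The first is the propagation argument of~\cite{DMPT}, with $2$-types in place of $1$-types.

\begin{lemma}\label{lem:ball}
Let $\rho\in\N$, and let $H$ be a $\Tt_2(B)$-flip of $G$ in which every closed neighborhood meets at most $\mu$ parts of $\Tt_{\rho+1}(B)$. Then every ball of radius $\rho$ in $H$ meets at most $\mu^\rho$ parts of $\Tt_2(B)$.
\end{lemma}
\begin{proof}
Let $2\le t\le\rho+1$, and let $x,x'$ have the same $(t+1)$-type. They have the same attachment in $G$ to each $t$-type $Y$. Both $\{x,x'\}$ and $Y$ lie within single $2$-types, so the attachments also agree in $H$. Hence $N_H[x]$ and $N_H[x']$ meet the same $t$-types, and there are at most $\mu$ of them. By induction on $j=0,\dots,\rho$, a ball of radius $j$ meets at most $\mu^j$ parts of $\Tt_{\rho+2-j}(B)$.
\end{proof}

The second lemma is essentially due to Drabik et al.~\cite[Theorem~5.1]{DDG}; see also~\cite{DMT}. We include a proof because we need the construction to be independent of $r$.

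\begin{lemma}\label{lem:convert}
Let $\Pp_0,\dots,\Pp_m$ be ever coarser partitions of $V$, starting with singletons. In time $\Oh((m+1)n^3)$ one can compute a merge sequence of length $m+2$ with the following property, for all $r,k\in\N$. Suppose that $|\Pp_m|\le k$, and that for each $i\in[m]$ there is a $\Pp_i$-flip in which every ball of radius $5r+1$ meets at most $k$ parts of $\Pp_{i-1}$. Then the radius-$r$ width is at most $\gamma_1k^2$.
\end{lemma}
\begin{proof}
For parts $X,Y$ of a partition $\Pp$, let $F_{XY}$ be the graph on $X\cup Y$ formed by the edges of $G$ that join $X$ to $Y$. Let $\overline F_{XY}$ be formed by the non-edges that join $X$ to $Y$. We allow $X=Y$. Let $C(\Pp)$ consist of the pairs $uv$, with $u\in X$ and $v\in Y$ for some parts $X,Y$, that are at distance at most $5$ in both $F_{XY}$ and $\overline F_{XY}$. Breadth-first search computes $C(\Pp)$ in time $\Oh(n^3)$. Let $\Pp'$ be the common refinement of $\Pp$ and $\Tt_1(\rep(\Pp))$.

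We first show that $\Pp'$ is homogeneous modulo $C(\Pp)$. Let $X',Y'\in\Pp'$ lie in parts $X,Y\in\Pp$ with representatives $x_0,y_0$. Suppose that $uv$ is an edge and $u'v'$ is a non-edge, both outside $C(\Pp)$, with $u,u'\in X'$ and $v,v'\in Y'$. Then $u,v$ are at distance more than $5$ in $\overline F_{XY}$, and so are $u',v'$ in $F_{XY}$. If $X'=\{x_0\}$, then $v$ and $v'$ differ in their adjacency to $x_0$, which is impossible. The same goes for $Y'=\{y_0\}$. So none of the four vertices is a representative. Let $a\in\{0,1\}$ be the common adjacency of $X'$ to $y_0$, and let $b$ be that of $Y'$ to $x_0$.
\begin{itemize}
\item If $a=b=1$, then $u'y_0uvx_0v'$ is a walk of length $5$ in $F_{XY}$.
\item If $a=b=0$, then $uy_0u'v'x_0v$ is a walk of length $5$ in $\overline F_{XY}$.
\item If $a=1$ and $b=0$, then $X'\ne Y'$, so $u\ne v'$. If $uv'$ is an edge, then $u'y_0uv'$ is a walk in $F_{XY}$. Otherwise $uv'x_0v$ is a walk in $\overline F_{XY}$. The case $a=0$, $b=1$ is symmetric.
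\end{itemize}
Each case is a contradiction.

Put $R_i=\bigcup_{j\le i}C(\Pp_j)$. Since the sets of representatives are nested, $\Pp'_i$ refines $\Pp'_{i+1}$. Thus $(\Pp'_0,R_0),\dots,(\Pp'_m,R_m),(\{V\},\binom V2)$ is a merge sequence. Its last step has width at most $|\Pp'_m|\le k\cdot\gamma_1k$.

Now let $i\in[m]$ and $u\in V$, and let $H$ be the assumed $\Pp_i$-flip. For $j\le i$, the graph $H$ is a $\Pp_j$-flip, so it contains $F_{XY}$ or $\overline F_{XY}$ for all $X,Y\in\Pp_j$. Hence $U:=\Ball^r_{R_i}[u]\subseteq\Ball^{5r}_H[u]$. Let $S=\rep(\Pp_{i-1})\cap\Ball_H^{5r+1}[u]$, so $|S|\le k$. Suppose that $x,x'\in U$ lie in one part of $\Pp_{i-1}$ but in different parts of $\Pp'_{i-1}$. Then some $y\in\rep(\Pp_{i-1})$ is one of $x,x'$, or is adjacent to exactly one of them in $G$, and hence in $H$. In either case $y\in S$. So the $\Pp'_{i-1}$-part of a vertex of $U$ is determined by its $\Pp_{i-1}$-part and its $1$-type over $S$. This leaves at most $k\cdot\gamma_1k$ possibilities.
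\end{proof}

Let $\Sigma(G)$ be the result of applying Lemma~\ref{lem:convert} to the partitions $\Pp_i=\Tt_2(B_i)$ given by the Chain Theorem. The following bound needs no assumption on $G$.

\begin{theorem}\label{thm:explicit}
For every graph $G$ and every $r\in\N$, the radius-$r$ width of $\Sigma(G)$ is at most $\bigl(2^{5r+9}\gamma_{5r+2}(G)\bigr)^{40r+9}$.
\end{theorem}
\begin{proof}
Let $s=5r+2$ and $\kappa=2^{s+7}\gamma_s$. For $i\in[m]$, the flip $H$ from the Chain Theorem is also a $\Tt_2(B_{i-1})$-flip. By Lemma~\ref{lem:ball}, its balls of radius $5r+1$ meet at most $k=\kappa^{4(5r+1)}$ parts of $\Pp_{i-1}$. Also $|\Pp_m|\le\gamma_2\le k$. Lemma~\ref{lem:convert} gives width at most $\gamma_1k^2\le\kappa^{40r+9}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
The length and the running time follow from the Chain Theorem and Lemma~\ref{lem:convert}. For the width, combine Theorems~\ref{thm:explicit} and~\ref{thm:count}.
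\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The graphs $H$ whose $1$-subdivision lies in $\mathscr S_q(\Cc)$ form a class that is closed under subgraphs and transducible from $\Cc$. This class is monadically dependent, hence nowhere dense~\cite{AA}, and so its members have $|V(H)|^{1+o(1)}$ edges~\cite{NO}. Thus $\delta_q(G)\le n^{o(1)}$ on $\Cc$, and part (a) of Theorem~\ref{thm:main} gives the first assertion. The second combines parts (a) and (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
As recalled in the introduction, (1)$\Rightarrow$(2)$\Rightarrow$(4) and (1)$\Rightarrow$(3) are known~\cite{DT,Tor,BG}. The class $\mathscr S_q(\Cc)$ is transducible from $\Cc$ and has no $4$-cycles. Under (4), it has bounded expansion, which bounds $\delta_q$. Under (3), it has linear neighborhood complexity. This also bounds $\delta_q$, since the subdividing vertices have distinct neighborhoods among the branch vertices. So each of (3) and (4) implies (5). A class satisfying (5) does not transduce all $1$-subdivisions, so it is monadically dependent, and Theorem~\ref{thm:main}(a) gives (6). Finally, (6)$\Rightarrow$(1) is trivial.
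\end{proof}

\section{Proof of the Counting Theorem}\label{sec:count}

An equivalence relation on a subset of $V$ is \emph{$q$-definable} if it is the set of pairs satisfying some $q$-formula in some $q$-coloring of $G$. A \emph{transversal} contains one vertex from each class.

\begin{lemma}[Pairing Lemma]\label{lem:pair}
Let $E_1,E_2$ be $q$-definable equivalence relations on $Y\subseteq V$, each with at most $N$ classes. Then $E_1\cap E_2$ has at most $7\delta_{2q+3}(G)\cdot N$ classes.
\end{lemma}
\begin{proof}
Choose transversals $Z_1,Z_2,Y_0$ of $E_1,E_2,E_1\cap E_2$, respectively, and let $Z=Z_1\cup Z_2$. Let $z_j(y)$ be the vertex of $Z_j$ that is $E_j$-equivalent to $y$. The map $y\mapsto(z_1(y),z_2(y))$ is injective on $Y_0$. Discard from $Y_0$ the at most $2N$ vertices in $Z$, and the at most $N$ vertices with $z_1(y)=z_2(y)$. Among the others, keep one vertex for each unordered pair $\{z_1(y),z_2(y)\}$ that occurs. The remaining set $Y_1$ satisfies $|Y_1|\ge(|Y_0|-3N)/2$. The formula
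\[x\in Y_1\wedge\bigl((y\in Z_1\wedge E_1(x,y))\vee(y\in Z_2\wedge E_2(x,y))\bigr)\]
is a $(2q+3)$-formula. On $Y_1\cup Z$, it defines the $1$-subdivision of a graph with vertex set $Z$ and $|Y_1|$ edges. So $|Y_1|\le2N\delta_{2q+3}(G)$, and the bound follows.
\end{proof}

For a formula $\theta(x,y)$ and a colored graph, the \emph{trace} of $u$ on $A\subseteq V$ is $\{a\in A:\theta(u,a)\}$. Write $u\equiv_Av$ if $u$ and $v$ have the same trace on $A$, and let $\tr(A)$ be the number of traces on $A$. The induction in the next proof follows~\cite{DMMPT}. The extremal choice of $A_0$ and the use of the Pairing Lemma inside each round make the bound independent of $|A|$.

\begin{lemma}\label{lem:trace}
For every formula $\theta(x,y)$ and $d\in\N$ there are $q,c\in\N$ with the following property. Let $G^+$ be a coloring of a graph $G$ in which the traces on $V$ have VC dimension at most $d$. Then $\tr(A)\le c\cdot\delta_q(G)^{2d+2}\cdot|A|$ for every non-empty $A\subseteq V$.
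\end{lemma}
\begin{proof}
Let $K\ge1$ be the maximum of $\tr(A)/|A|$ over non-empty sets $A$, attained at $A_0$, and let $m=|A_0|$. Then
\begin{equation}\label{eq:small}
\tr(A)\le m\qquad\text{whenever }|A|\le m/K.
\end{equation}
All equivalence relations below will be $q'$-definable for some $q'$ that depends only on $\theta$ and $d$. Let $q=2q'+3$, $\lambda=7\delta_q(G)$, and $L=96d^2(1+\ln K)$.

For $j=0,1,\dots$, we construct sets $A_j\subseteq A_0$ and $Y_j\subseteq V$, and an equivalence relation $E_j$ on $Y_j$, such that:
\begin{enumerate}[label=(\roman*)]
\item within each class of $E_j$, the traces on $A_j$ are pairwise distinct and have VC dimension at most $d-j$;
\item $E_j$ has at most $\lambda^jm$ classes, and is defined by a formula depending only on $\theta$ and $j$;
\item $|Y_j|\ge Km/L^j$.
\end{enumerate}
Let $Y_0$ be a transversal of $\equiv_{A_0}$, and let $E_0$ have a single class. We stop as soon as $|Y_j|<2\lambda^{j+1}m$. This happens for some $j\le d$, since for $j=d$ the classes are singletons by (i). At that point (iii) gives $K\le2\lambda^{d+1}L^d$. As $L^d=\Oh_d(\sqrt K)$, we get $K=\Oh_d(\lambda^{2d+2})$, as required. It remains to perform a step when $j<d$ and $|Y_j|\ge2\lambda^{j+1}m$.

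\emph{Finding many Hamming edges.}
For $A\subseteq A_j$, let $\Gamma(A)$ be the graph whose nodes are the classes of $E_j\cap{\equiv_A}$. Two nodes are adjacent if they lie in one $E_j$-class and their traces on $A$ differ in exactly one element, called the \emph{label} of the edge. Deleting $a$ from $A$ decreases the number of nodes by exactly the number of edges labeled $a$.

The graph $\Gamma(A_j)$ has $|Y_j|$ nodes. If $|A|\le m/K$, then by \eqref{eq:small}, (ii), and the Pairing Lemma, $\Gamma(A)$ has at most $\lambda^{j+1}m\le|Y_j|/2$ nodes. Choose $A_{j+1}\subseteq A_j$ so that the number $e$ of edges of $\Gamma(A_{j+1})$ is as large as possible. Starting from $A=A_j$, repeatedly delete an element that labels the fewest edges of $\Gamma(A)$, until $|A|\le m/K$. A deletion from a set of size $t$ loses at most $e/t$ nodes. Therefore
\[\frac{|Y_j|}2\le\sum_{m/K<t\le m}\frac et\le e\,(1+\ln K).\]

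\emph{Selecting one label per node.}
Apply \ref{f:hlw} to the non-isolated nodes of $\Gamma(A_{j+1})$ within each $E_j$-class. It follows that there are at least $e/d$ non-isolated nodes, and that their average degree is at most $2d$. So at least $e/(2d)$ nodes have degree between $1$ and $4d$. The edges at a node have distinct labels. Form $A^*\subseteq A_{j+1}$ by including each element independently with probability $p=1/(4d)$. Each of these nodes has exactly one incident label in $A^*$ with probability at least $p(1-p)^{4d-1}\ge1/(12d)$. Fix $A^*$ for which at least $e/(24d^2)$ nodes have this property.

Choose one vertex $y$ from each such node, and let $f(y)\in A^*$ be its unique selected label. Let $Y_{j+1}$ consist of at least half of the chosen vertices, all with the same truth value of $\theta(y,f(y))$. Then $|Y_{j+1}|\ge e/(48d^2)\ge|Y_j|/L$, which gives (iii). Let $E_{j+1}$ relate $y,y'\in Y_{j+1}$ if $E_j(y,y')$ and $f(y)=f(y')$.

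\emph{Checking the invariants.}
For $y\in Y_{j+1}$, we have $f(y)=a$ if and only if $a\in A^*$ and some vertex $E_j$-equivalent to $y$ has a trace on $A_{j+1}$ that differs from that of $y$ exactly at $a$. So $f$ and $E_{j+1}$ are defined by fixed formulas, with new colors for $A_{j+1}$, $A^*$, and $Y_{j+1}$. As $f$ takes at most $m$ values, the Pairing Lemma gives (ii).

For (i), let $C$ be an $E_{j+1}$-class with label $a$, contained in the $E_j$-class $C'$. Its vertices come from distinct nodes, so they have distinct traces on $A_{j+1}$. Suppose that these traces shatter $W\subseteq A_{j+1}$. Since $\theta(\cdot,a)$ is constant on $C$, we have $a\notin W$. Each vertex of $C$ has a partner in $C'$ whose trace on $A_{j+1}$ differs only at $a$. So the traces of $C'$ shatter $W\cup\{a\}$, and $|W|\le d-j-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
By \ref{f:bs}, Lemma~\ref{lem:trace} applies on $\Cc$ to every fixed formula. We use induction on $s$. For $s=1$, apply it to the adjacency relation; the singleton types contribute at most $|B|$ further parts.

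For the inductive step, let $X=\rep(\Tt_s(B))$, so that $|X|\le\gamma_s\max(|B|,1)$. For $b\in\{0,1\}$, let $\theta_b(x,y)$ be a formula saying that $b$ belongs to the attachment of $x$ to the $s$-type of $y$ over $B$. Equality of $(s+1)$-types is the intersection of three equivalence relations: equality of $s$-types, of $\theta_0$-traces on $X$, and of $\theta_1$-traces on $X$. All three are defined by fixed formulas. By Lemma~\ref{lem:trace}, each has at most $c\,\delta_q(G)^c|X|$ classes, where $q$ and $c$ depend only on $\Cc$ and $s$. After increasing $q$, two applications of the Pairing Lemma give $\gamma_{s+1}\le\lceil49c\,\delta_q(G)^{c+2}\gamma_s\rceil$.
\end{proof}

\section{Proof of the Chain Theorem}\label{sec:chain}

\subsection{The procedure}

The procedure does not know the numbers $\gamma_s$. It keeps estimates $g_1\le g_2\le\dots$, initially all equal to $1$. Put
\[k_s=2^{s+6}g_s,\]
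and call $s$ \emph{active} if $k_s<n$. The active indices form an initial segment of length at most $\log n$. A set $B$ \emph{refutes} $g_s$ if $|\Tt_s(B)|>g_s\max(|B|,1)$. When the procedure finds such a set for an active $s$, it raises all $g_{s'}$ with $s'\ge s$ to at least $2g_s$ and starts a new \emph{run}. A refuted estimate is smaller than $\gamma_s$. Hence $g_s\le2\gamma_s\le2n$ always holds, and there are $\Oh(\log^2n)$ runs.

A run starts with $B_0=V$ and $B_1=\dots=B_m=\emptyset$. To \emph{insert a vertex at level $i$} means to add it to each of $B_1,\dots,B_i$. For every $i\in[m]$ and active $s$, we keep a partition $\Dd_{i,s}$ of $V$ into \emph{blocks}, initially $\{V\}$. Blocks are created unmarked and may later be marked. We also write
\[X_{i,s}=\rep(\Tt_s(B_{i-1})).\]
During a run, the sets $B_i$ only grow, and therefore so do the sets $X_{i,s}$.

The following rules are applied in any order, for any $i\in[m]$ and active $s$, until none applies. In them, $k$ stands for $k_s$.
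\begin{enumerate}[label=(R\arabic*)]
\item\label{r1} If a vertex $w$ crosses more than $k$ parts of $\Tt_s(B_i)$, insert $w$ at level $i$.
\item\label{r2} Suppose that for a vertex $w$ and a block $Z\in\Dd_{i,s}$, both $Z\cap N(w)$ and $Z\setminus N(w)$ contain at least $k^2$ vertices of $X_{i,s}$. Then replace $Z$ by these two blocks, and insert $w$ at level $i$.
\item\label{r3} Suppose that an unmarked block $Z\in\Dd_{i,s}$ contains at least $4k^2$ vertices of $X_{i,s}$. Then mark $Z$ and choose $W_Z\subseteq Z\cap X_{i,s}$ of size $4k^2$. Insert at level $i$ a set of at most $6\log k+1$ vertices that meets every set $(N(u)\sd N(v))\cap W_Z$ of size greater than $2k^2$.
\end{enumerate}
To execute \ref{r3}, we first test whether $W_Z$ refutes $g_1$. If it does not, there are at most $4k^2g_1\le k^3$ neighborhoods in $W_Z$, and so at most $k^6$ sets to meet. Each covers more than half of $W_Z$, so we can repeatedly pick a vertex that lies in more than half of the remaining sets. This takes at most $6\log k+1$ vertices.

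At the start of a run, and after every application of a rule, we test whether one of $B_0,\dots,B_m$ refutes an active estimate. Note that $\Tt_1(B_i)$ always refines $\Dd_{i,s}$, since blocks are only split by neighborhoods of vertices of $B_i$.

\subsection{Geometric decay}

\begin{lemma}\label{lem:decay}
Consider a moment of a run at which all tests have been passed. Then $|B_i|\le|B_{i-1}|/2$ for all $i\in[m]$. In particular, $B_m=\emptyset$. Moreover, the run has so far applied rules $\Oh(n)$ times.
\end{lemma}
\begin{proof}
Let an application of \ref{r1} or \ref{r2} cost $1$, and let an application of \ref{r3} cost $6\log k_s+1$. The cost bounds the number of inserted vertices. Fix $i$ and an active $s$, and put $k=k_s$, $X=X_{i,s}$, and $b=\max(|B_{i-1}|,1)$. As the tests have been passed, both $|X|$ and $|\Tt_s(B_i)|$ are at most $g_sb$.

Inserting $w$ splits every part of $\Tt_s(B_i)$ that $w$ crosses. So each application of \ref{r1} increases $|\Tt_s(B_i)|$ by more than $k$, and their total cost is at most $g_sb/k$.

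Suppose that \ref{r2} was applied $t$ times. If $t\ge1$, then each of the $t+1$ current blocks contains at least $k^2$ vertices of $X$, so $t+1\le|X|/k^2$. Exactly $2t+1$ blocks have existed, and each triggers \ref{r3} at most once. If \ref{r3} was applied at all, then $|X|\ge4k^2$. So, whether or not $t=0$, it was applied at most $2|X|/k^2$ times. Since $k\ge128$, the total cost of \ref{r2} and \ref{r3} is at most
\[(12\log k+3)\,\frac{|X|}{k^2}\le\frac{|X|}k\le\frac{g_sb}k.\]

Summing over $s$, the total cost at level $i$ is at most $\sum_s2^{-s-5}b\le b/4$. If $B_{i-1}=\emptyset$, this is less than $1$, so no rule was applied at level $i$. In either case, at most $|B_{i-1}|/4$ vertices were inserted at level $i$. With $B_{m+1}=\emptyset$, we obtain
\[|B_i|\le|B_{i-1}|/4+|B_{i+1}|\qquad\text{for all }i\in[m].\]
Now use downward induction on $i$. If $|B_{i+1}|\le|B_i|/2$, which holds for $i=m$, then this inequality gives $|B_i|\le|B_{i-1}|/2$. Finally, $|B_m|\le n/2^m<1$, and the total cost over all levels is at most $\sum_i|B_{i-1}|/4\le n/2$.
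\end{proof}

\paragraph{Runtime.}
By Lemma~\ref{lem:decay}, every run ends after $\Oh(n)$ applications. After each, we recompute $\Tt_s(B_i)$, perform the tests, and look for an applicable rule. Counting neighbors in each part and using radix sort, this takes time $\Oh(n^2)$ for each of the $\Oh(\log^2n)$ pairs $(i,s)$. The greedy choice in \ref{r3} takes time $\Oh(n^2k_s^2\log n)$, and is made $\Oh(n/k_s^2)$ times for each pair $(i,s)$. The total over all runs is $n^3(\log n)^{\Oh(1)}$.

\subsection{Finding the flip}

We output the sets $B_i$ at the end of the last run, when no rule applies. Fix $i\in[m]$ and $s\ge2$, and let $k=k_s\le2^{s+7}\gamma_s$. We need a $\Tt_2(B_i)$-flip whose closed neighborhoods meet at most $k^4$ parts of $\Tt_s(B_{i-1})$. If $s$ is not active, then $n\le k$ and $G$ itself will do. So assume that $s$ is active, and write
\[\Ff=\Tt_s(B_{i-1}),\qquad\Pp=\Tt_2(B_i),\qquad\Qq=\Tt_1(B_i),\qquad\Dd=\Dd_{i,s}.\]
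Each of these partitions refines the next. Let $X=\rep(\Ff)$.

Since \ref{r1} does not apply, every vertex crosses at most $k_1\le k$ parts of $\Qq$. Every vertex also crosses at most $k$ parts of $\Ff$. For $i\ge2$ this follows from \ref{r1} at level $i-1$, and for $i=1$ the parts of $\Ff$ are singletons.

Call a block $Z\in\Dd$ \emph{heavy} if $|Z\cap X|\ge4k^2$. Let $v$ be a vertex and $Z$ a heavy block. Since \ref{r2} does not apply, exactly one of $Z\cap N(v)$ and $Z\setminus N(v)$ contains fewer than $k^2$ vertices of $X$. Put $\maj(v,Z)=0$ in the first case and $\maj(v,Z)=1$ in the second. For blocks that are not heavy, put $\maj(v,Z)=0$.

\begin{claim}\label{cl:maj}
The value $\maj(v,Z)$ depends only on $Z$ and the $1$-type of $v$ over $B_i$.
\end{claim}
\begin{proof}
Suppose that $\maj(u,Z)\ne\maj(v,Z)$. Then $Z$ is heavy, and it is marked because \ref{r3} does not apply. The set $N(u)\sd N(v)$ misses fewer than $2k^2$ vertices of $Z\cap X$. So it contains more than $2k^2$ vertices of $W_Z\subseteq Z\cap X$, and hence it meets $B_i$. Thus $u$ and $v$ have different $1$-types.
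\end{proof}

For a vertex $v$, let $M(v)$ be the union of the parts $Q\in\Qq$ of the following two kinds:
\begin{itemize}
\item the attachment of $v$ to $Q$ is $\{1\}$;
\item $v$ crosses $Q$, and $\maj(v,Z)=1$ for the block $Z\supseteq Q$.
\end{itemize}
By Claim~\ref{cl:maj} and the definition of $2$-types, $M(v)$ depends only on the part $A\in\Pp$ containing $v$. We denote it by $M(A)$. It is a union of parts of $\Pp$.

Apart from $v$ itself, the set $N(v)\sd M(A)$ lies in the at most $k$ parts of $\Qq$ crossed by $v$. In each such part, it has fewer than $k^2$ vertices of $X$ if the surrounding block is heavy, and fewer than $4k^2$ otherwise. Hence
\begin{equation}\label{eq:mismatch}
|(N(v)\sd M(A))\cap X|\le4k^3\qquad\text{for all }v\in A\in\Pp.
\end{equation}

The relation ``$A'\subseteq M(A)$'' need not be symmetric. We repair this by a majority vote, as in the Symmetrization Lemma of~\cite{DMPT}. Every part of $\Pp$ meets $X$. Let $M'(A)$ be the union of the parts $A'\in\Pp$ for which more than half of the pairs in $(A\cap X)\times(A'\cap X)$ are edges. This condition is symmetric in $A$ and $A'$. So it defines a $\Pp$-flip $H$ with
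\[N_H(v)=(N(v)\sd M'(A))\setminus\{v\}\qquad\text{for }v\in A\in\Pp.\]
If $A'\subseteq M(A)\sd M'(A)$, then at least half of the pairs $(x,x')\in(A\cap X)\times(A'\cap X)$ satisfy $x'\in N(x)\sd M(A)$. Summing over such $A'$ and using \eqref{eq:mismatch}, we get
\[\tfrac12\,|A\cap X|\cdot|(M(A)\sd M'(A))\cap X|\le\sum_{x\in A\cap X}|(N(x)\sd M(A))\cap X|\le|A\cap X|\cdot4k^3.\]
So $M(A)\sd M'(A)$ contains at most $8k^3$ vertices of $X$. With \eqref{eq:mismatch}, this yields $|N_H(v)\cap X|\le12k^3$ for every $v$.

Finally, let $F\in\Ff$ meet $N_H[v]$. If $v\notin F$ and $v$ does not cross $F$ in $G$, then $F\subseteq N_H(v)$, because $F$ lies in one part of $\Pp$. In that case the representative of $F$ belongs to $N_H(v)\cap X$. Hence $N_H[v]$ meets at most $12k^3+k+1\le k^4$ parts of $\Ff$. This proves the Chain Theorem.\qed

\section{The lower bound}\label{sec:lower}

We now prove Theorem~\ref{thm:main}(b). Fix a monadically dependent class $\Cc$ and $q\in\N$, and put $\rho=2^{q+1}$. Let $G^+$ be a $q$-coloring of $G\in\Cc$, and let $\varphi(x,y)$ be a $q$-formula.

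\begin{lemma}\label{lem:rows}
There is $c\in\N$, depending only on $\Cc$ and $q$, with the following property. Let $\Pp$ be homogeneous modulo $R$, and let $U\subseteq V$ be such that $L=\Ball^\rho_R[U]$ meets at most $k$ parts of $\Pp$. Then, in $\varphi(G^+)$, the vertices of $U$ have at most $ck^c$ distinct neighborhoods in $V\setminus L$.
\end{lemma}
\begin{proof}
Let $\ell(x)=\dist_R(x,U)$. The \emph{profile} of $x\in L$ consists of $\ell(x)$ and the set of $G$-neighbors $y$ of $x$ with $\ell(y)\ge\ell(x)+2$. No pair $xy$ with $\ell(y)\ge\ell(x)+2$ is in $R$. So the profile is determined by $\ell(x)$ and the $\Pp$-part of $x$, and there are at most $(\rho+1)k$ profiles.

We define equivalence relations $\sim_j$ on non-empty tuples from $L$ of a common length. Put $\bar a\sim_0\bar a'$ if the tuples have the same atomic type in $G^+$ and corresponding entries have the same profile. Put $\bar a\sim_{j+1}\bar a'$ if $\bar a\sim_j\bar a'$ and the extensions $\bar ab$ and $\bar a'b$, for $b\in L$, realize the same set of $\sim_j$-classes. For each $j$ and each length, $\sim_j$ is defined by a fixed formula, once we add colors for the sets $\ell^{-1}(0),\dots,\ell^{-1}(\rho+1)$.

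For fixed $j$ and $t$, the number of $\sim_j$-classes of $t$-tuples is polynomial in $k$. This is clear for $j=0$. For the inductive step, let $\Omega$ be a transversal of $\sim_j$ on $(t+1)$-tuples. The $\sim_{j+1}$-class of $\bar a$ is determined by its $\sim_j$-class and the set $\{\bar y\in\Omega:\exists b\in L\ \ \bar ab\sim_j\bar y\}$. By \ref{f:bs} and \ref{f:ss}, there are at most $(|\Omega|+1)^d$ such sets, where $d$ depends only on $\Cc,q,j,t$.

It remains to show the following: if $u,u'\in U$ satisfy $u\sim_qu'$, and $w\notin L$, then Duplicator wins the $q$-round Ehrenfeucht--Fra\"\i ss\'e game on $(G^+,u,w)$ and $(G^+,u',w)$. She divides the pebbles into inner and outer ones. With $j$ rounds left, she maintains an integer $\alpha\le\rho-2^{j+1}$ such that:
\begin{itemize}
\item the two inner tuples are $\sim_j$-equivalent, and their entries satisfy $\ell\le\alpha$;
\item the two outer tuples are identical, and their entries satisfy $\ell\ge\alpha+2^{j+1}$.
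\end{itemize}
Initially $u,u'$ are inner, $w$ is outer, and $\alpha=0$. Suppose Spoiler picks $x$ with $\ell(x)\le\alpha+2^j$. Then $x\in L$, and Duplicator makes it inner, answers according to $\sim_j$, and increases $\alpha$ by $2^j$. Otherwise she makes $x$ outer and answers with $x$ itself. Both moves preserve the invariant. At the end, $\ell$ is larger by at least $2$ on outer pebbles than on inner ones. So inner and outer pebbles are distinct, and the adjacencies between them are determined by the profiles. Hence the pebbles form a partial isomorphism.
\end{proof}

Let $k\in\N$, $t=ck^c$, and $z=2t(2t+1)$. Let $F$ be an induced subgraph of $\varphi(G^+)$ that is the $1$-subdivision of a graph $H$. Call an edge $uv$ of $F$ \emph{$R$-long} if $\dist_R(u,v)>3\rho$. Call a branch vertex $v$ \emph{$R$-poor} if $\Ball_R^{6\rho}[v]$ contains at most $z$ branch vertices.

\begin{lemma}\label{lem:poor}
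Suppose that $H$ has minimum degree greater than $2z$. Let $\Pp$ be homogeneous modulo $R$, and let $Y\subseteq V$ be such that $\Ball_R^{4\rho}[Y]$ meets at most $k$ parts of $\Pp$. Then $Y$ contains at most $z$ branch vertices that are $R$-poor.
\end{lemma}
\begin{proof}
Let $Y'=\Ball_R^{3\rho}[Y]$. Consider a matching of $R$-long edges $u_iv_i$ with $u_i\in Y'$. We claim that it has at most $t(2t+1)$ edges. Suppose otherwise. We find a set $I$ of more than $t$ indices such that $\dist_R(u_i,v_j)>\rho$ for all $i,j\in I$.

If some $v_j$ has more than $t$ of the $u_i$ within distance $\rho$, let $I$ be the set of their indices. These $u_i$ are pairwise within distance $2\rho$ and the edges are long, so $I$ is as required. Otherwise, draw an arc from $j$ to $i$ whenever $\dist_R(v_j,u_i)\le\rho$. This digraph has no loops and has out-degree at most $t$. So it is $(2t+1)$-colorable, and we let $I$ be a largest color class.

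By Lemma~\ref{lem:rows} for $U=\{u_i:i\in I\}$, two vertices $u_i,u_j\in U$ have the same neighbors among $\{v_h:h\in I\}$. Then $u_iv_iu_jv_j$ is a $4$-cycle in $F$, which is impossible. This proves the claim.

Taking the endpoints of a maximal matching, we obtain a set $Z$ of at most $z$ vertices that covers all $R$-long edges with an endpoint in $Y'$. Let $v\in Y\setminus Z$ be a branch vertex. More than $z$ of the paths $vxw$ of $F$ leading to other branch vertices avoid $Z$. On such a path, $vx$ is not long, so $x\in Y'$, and so $xw$ is not long either. Thus $\dist_R(v,w)\le6\rho$ for more than $z$ branch vertices $w$, and $v$ is not $R$-poor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $r=10\rho$ and $k=\min(\mw_r(G),\fw_r(G))$, and define $z$ from $k$ as above. We show that $\delta_q(G)\le2z$. Suppose not. Passing to a subgraph, we find $G^+$, $\varphi$, $F$, and $H$ as above such that $H$ has minimum degree greater than $2z$. In particular, there are more than $z$ branch vertices.

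Suppose that $\fw_r(G)=k$. If $G'$ is a $\Pp$-flip with $|\Pp|\le k$, then $\Pp$ is homogeneous modulo $E(G')$. By Lemma~\ref{lem:poor} with $Y=V$, at most $z$ branch vertices are $E(G')$-poor. The runner starts at a branch vertex that is not poor in $G_0$. From a vertex that is not poor in $G_{i-1}$, she can reach more than $z$ branch vertices, and one of them is not poor in $G_i$. Such a vertex is not isolated in $G_i$. So she is never caught, a contradiction.

Suppose that $\mw_r(G)=k$, as witnessed by $(\Pp_1,R_1),\dots,(\Pp_m,R_m)$. We show by induction on $i$ that all branch vertices are $R_i$-poor. For $i=1$, the partition $\Pp_1$ consists of singletons, so balls of radius $r$ in $R_1\subseteq R_2$ have at most $k\le z$ vertices. For the inductive step, let $Y=\Ball^{6\rho}_{R_{i+1}}[v]$. Then $\Ball^{4\rho}_{R_i}[Y]\subseteq\Ball^r_{R_{i+1}}[v]$ meets at most $k$ parts of $\Pp_i$. All branch vertices are $R_i$-poor, so by Lemma~\ref{lem:poor}, at most $z$ of them lie in $Y$. Thus $v$ is $R_{i+1}$-poor. Finally, Lemma~\ref{lem:poor} applied to $(\Pp_m,R_m)$ and $Y=V$ shows that there are at most $z$ branch vertices, a contradiction.
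\end{proof}

\section{Conclusions}\label{sec:conclusions}

Three questions remain open. First, the rank $q$ in Theorem~\ref{thm:main}(a), and hence the radius $r'$ in Corollary~\ref{cor:main}, depends on the class. The reason is that the formulas in Lemma~\ref{lem:trace} grow with the VC dimension. Is $\mw_r(G)$ bounded by a function of $\fw_{r'}(G)$, for some $r'$ depending only on $r$?

Second, Drabik et al.~\cite{DDG} conjecture that classes of bounded merge-width have bounded \emph{short} merge-width, which would give them adjacency labels of length $\Oh(\log n)$. This asks for merge sequences of logarithmic length in which every part is a union of boundedly many parts of the previous partition. The sequence $\Sigma(G)$ meets the first requirement, but need not meet the second.

Third, on classes of bounded twin-width, our algorithm finds merge sequences of bounded width, but not contraction sequences. It therefore does not settle the problem of approximating twin-width.

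\begin{thebibliography}{99}
\small
\bibitem{AA} H.~Adler and I.~Adler. Interpreting nowhere dense graph classes as a classical notion of model theory. \emph{European J. Combin.} 36:322--330, 2014.
\bibitem{BS} J.~T.~Baldwin and S.~Shelah. Second-order quantifiers and the complexity of theories. \emph{Notre Dame J. Formal Logic} 26(3):229--303, 1985.
\bibitem{BG} M.~Bonamy and C.~Geniet. $\chi$-boundedness and neighbourhood complexity of bounded merge-width graphs. arXiv:2504.08266.
\bibitem{DDG} K.~Drabik, M.~Dumas, C.~Geniet, J.~Nowakowski, M.~Pilipczuk, and S.~Toru\'nczyk. Variants of merge-width and applications. arXiv:2602.23867.
\bibitem{DGP} J.~Dreier, J.~Gajarsk\'y, and M.~Pilipczuk. Efficient reversal of transductions of sparse graph classes. arXiv:2601.14906.
\bibitem{DMMPT} J.~Dreier, N.~M\"ahlmann, R.~McCarty, M.~Pilipczuk, and S.~Toru\'nczyk. Neighborhood complexity and radius-1 merge-width in monadically dependent graph classes. arXiv:2607.10941.
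\bibitem{DMPT} J.~Dreier, N.~M\"ahlmann, M.~Pilipczuk, and S.~Toru\'nczyk. Monadically dependent graph classes have almost bounded merge-width. arXiv:2611.06804.
\bibitem{DMT} J.~Dreier, N.~M\"ahlmann, and S.~Toru\'nczyk. First-order model checking on monadically dependent graph classes. arXiv:2611.08143.
\bibitem{DT} J.~Dreier and S.~Toru\'nczyk. Merge-width and first-order model checking. \emph{STOC 2025}. Full version: arXiv:2502.18065.
\bibitem{HLW} D.~Haussler, N.~Littlestone, and M.~K.~Warmuth. Predicting $\{0,1\}$-functions on randomly drawn points. \emph{Inform. and Comput.} 115(2):248--292, 1994.
\bibitem{MS} M.~Malliaris and S.~Shelah. Regularity lemmas for stable graphs. \emph{Trans. Amer. Math. Soc.} 366(3):1551--1585, 2014.
\bibitem{NO} J.~Ne\v{s}et\v{r}il and P.~Ossona de Mendez. \emph{Sparsity: Graphs, Structures, and Algorithms}. Springer, 2012.
\bibitem{Sauer} N.~Sauer. On the density of families of sets. \emph{J. Combin. Theory Ser. A} 13:145--147, 1972.
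\bibitem{Shelah} S.~Shelah. A combinatorial problem; stability and order for models and theories in infinitary languages. \emph{Pacific J. Math.} 41:247--261, 1972.
\bibitem{Tor} S.~Toru\'nczyk. Flip-width: Cops and Robber on dense graphs. \emph{FOCS 2023}. Full version: arXiv:2302.00352.
\end{thebibliography}

\end{document}
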